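\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\renewcommand{\H}{\mathbb H}\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathbb E}\newcommand{\eps}{\epsilon}
\newcommand{\sA}{\mathsf A}\newcommand{\sB}{\mathsf B}
\newcommand{\sG}{\mathsf G}\newcommand{\sT}{\mathsf T}
\newcommand{\be}{\mathbf e}\newcommand{\fh}{\mathfrak h}
\newcommand{\Prob}{\mathrm{Prob}^g_{\mathrm{WP}}}
\newcommand{\Sine}{\mathrm{Sine}_1}\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}\newtheorem*{rem*}{Remark}

\begin{document}
\title[GOE statistics for random surfaces]{Random hyperbolic surfaces of large genus have GOE eigenvalue statistics}
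\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Laplace spectrum of a Weil--Petersson random hyperbolic surface of genus $g$ at the scale $1/g$ of the spacing between eigenvalues. We prove that, with probability tending to one, the local statistics of the eigenvalues in any fixed interval above $\frac14$ are those of the Gaussian Orthogonal Ensemble. This is the large genus form of the Bohigas--Giannoni--Schmit conjecture. As applications, the level spacings follow the Gaudin--Mehta law, and almost all eigenfunctions are locally Gaussian random waves.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a closed hyperbolic surface of genus $g\ge2$. Write $N=4\pi(g-1)$ for its area and $0=\lambda_0<\lambda_1\le\cdots$ for its Laplace eigenvalues. Suppose that $X$ is drawn from the moduli space $\M_g$ according to the Weil--Petersson probability measure $\Prob$. The bottom of the spectrum is then well understood. Mirzakhani \cite{Mir13} proved a uniform gap for large genus. Wu--Xue \cite{WX22} and Lipnowski--Wright \cite{LW24} raised it to $\frac3{16}-\eps$, Anantharaman--Monk \cite{AM25} to $\frac14-\eps$, and Hide--Macera--Thomas \cite{HMT25} to $\frac14-O(g^{-c})$. Above $\frac14$, Monk \cite{Mon22} showed that the eigenvalues have asymptotic density $N\rho(E)$, where
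\[\rho(E)=\tfrac1{4\pi}\tanh\Big(\pi\sqrt{E-\tfrac14}\Big).\]

This work concerns the arrangement of the individual eigenvalues. Bohigas, Giannoni and Schmit \cite{BGS84} conjectured that a generic chaotic system with time reversal symmetry has the local statistics of the Gaussian Orthogonal Ensemble (GOE). Rudnick \cite{Rud23} took up this question on $\M_g$. He proved that a smooth count of the eigenvalues in a window has the GOE variance, if one first lets $g\to\infty$ and then shrinks the window. In that limit each window contains on the order of $g$ eigenvalues.

Fix a compact interval $I\subset(\frac14,\infty)$ of positive length. For $E\in I$ consider the configuration
\[\Xi_{X,E}=\sum_j\delta_{N\rho(E)(\lambda_j-E)}.\]
Let $\Sine$ be the bulk limit of the GOE, with intensity one. Our main result is as follows.

\begin{theorem}\label{main}
For any bounded function $F$ of configurations on $\R$ that is continuous in the vague topology, and any $\eps>0$,
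\[\lim_{g\to\infty}\Prob\left(X\in\M_g;\ \Big|\frac1{|I|}\int_IF(\Xi_{X,E})\,dE-\E F(\Sine)\Big|<\eps\right)=1.\]
\end{theorem}

\begin{rem*}
As in the conjecture, the statistics are collected along the spectrum of one typical surface. We do not treat a single deterministic energy, or the high energy limit on a fixed surface. The proof gives no rate of convergence.
\end{rem*}

\subsection*{Recent related works}
Rudnick's theorem was complemented by Rudnick--Wigman \cite{RW23,RW25}, and has analogues for twisted Laplacians \cite{MM24} and random covers \cite{Nau22}. For random covers, Kim--Tao \cite{KT26} proved a Weyl law with a power saving. None of these results reaches the level spacing. For random regular graphs of fixed degree, bulk universality was proved very recently, even at fixed energy, by He--Huang--Wang \cite{HHW26} and in \cite{OAI26}. The proof in \cite{HHW26} combines the Gaussian waves of Backhausz--Szegedy \cite{BS19}, a bound preventing loss of variance, switching identities, and the characterization of $\Sine$ by Bourgade--Huang \cite{BH26}. Our argument follows the same broad order. However, switchings and the local law known for graphs are not available on $\M_g$, and we use none of these results.

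\medskip
Let $p_{\rm GOE}$ be the Gaudin--Mehta spacing density of the GOE.

\begin{theorem}\label{spacing}
For every $s\ge0$, as $g\to\infty$ we have, in probability,
\[\frac{\#\{j;\ \lambda_j\in I,\ N\rho(\lambda_j)(\lambda_{j+1}-\lambda_j)\le s\}}{\#\{j;\ \lambda_j\in I\}}\longrightarrow\int_0^sp_{\rm GOE}.\]
\end{theorem}

The method also describes the eigenfunctions. A unit tangent vector $x\in UX$ determines a covering $\pi_x:\H\to X$. The \emph{local law} of a function $u$ on $X$ is the law of $u\circ\pi_x$ for uniformly random $x$. Let $\Phi_E$ be the spherical function of $\H$ with eigenvalue $E$. For a $J\times J$ matrix $\Sigma\ge0$, let $\nu_{E,\Sigma}$ be the law of the centered $\R^J$-valued Gaussian field on $\H$ with covariance $\Sigma\otimes\Phi_E$. We fix a metric for weak convergence of laws of fields (see Section \ref{sec-pre}).

\begin{theorem}\label{berry}
Fix $J\ge1$ and $\eps>0$. With probability tending to one, the following holds for every real orthonormal eigenbasis $(\varphi_j)$ of $X$. For all but $\eps g$ of the indices $j$ with $\lambda_j\in I$, the local law of $\sqrt N(\varphi_j,\dots,\varphi_{j+J-1})$ is within $\eps$ of $\nu_{\lambda_j,\Id}$.
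\end{theorem}

This proves Berry's random wave conjecture, in the Benjamini--Schramm form of Abert--Bergeron--Le Masson \cite{ABL}, for a density one set of eigenfunctions of a random surface.

\subsection*{Strategy on the proof of Theorem \ref{main}}
We replace the trace formula by integration by parts on $\M_g$. A vector $x\in UX$ determines a deformation $\mu_x$ of $X$ concentrated near $x$, and these deformations almost preserve the Weil--Petersson volume. Expand the resolvent near $x$ in the angular modes of $\H$, and subtract the real part of the resolvent of $\H$. After normalization this gives an infinite symmetric matrix $W$, which equals $i\,\Id$ for $\H$ itself. Along $\mu_x$ it moves by a Riccati equation
\[\delta W=\sA W-W\sA-\pi\rho\,(W\sB W+\sB),\]
with $\sA$ real antisymmetric and $\sB$ real symmetric. We use this equation twice.

First, at scales much larger than $1/N$, Theorem \ref{key} below shows that $\Im W$ is scalar. The Riccati equation then forces $W=i\,\Id$ or $\Im W=0$, and continuity in the scale excludes the second case.

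Second, at scale $1/N$, the residues of $W$ are given by independent Gaussian waves. So the law of $W$ is invariant under orthogonal matrices. Together with the Riccati equation this makes the law of the Cayley transform $S$ of each finite block invariant under $S\mapsto U^TSU$, for $U$ unitary. A direct comparison with the Circular Orthogonal Ensemble (COE) finishes the proof.

The essential input is the following analogue of \cite{BS19}, which is proved in the last section.

\begin{theorem}[\bf Key Gaussian Limit]\label{key}
Fix $E>\frac14$, $J\ge1$, $C>0$ and a sequence $\eps_g\to0$. There are sets $\mathcal A_g\subset\M_g$ with $\Prob(\mathcal A_g)\to1$ and with the following property. Let $X_g\in\mathcal A_g$. Let $\phi_g:X_g\to\R^J$ satisfy $\|\phi_g\|^2\le CN$ and be a combination of eigenfunctions with $|\lambda_j-E|\le\eps_g$. Then every subsequential limit of the local laws of $\phi_g$ is $\nu_{E,\Sigma}$ for some $\Sigma$.
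\end{theorem}

\subsection*{Notations}
We write $f\prec h$ if $f\le Ch$ with $C$ independent of $g$. The pairing $\ip uv=\int uv$ is bilinear, and is summed over components for vector valued functions. The Laplacian $\Delta$ is nonnegative. Its resolvent $(\Delta-z)^{-1}$ is $G(z)$ on $X$ and $G_0(z)$ on $\H$. We pass to subsequences freely, and omit $E$ from $\rho$ and $\Phi$.

\subsection*{Plan of the paper}
Section \ref{sec-pre} collects background, and Section \ref{sec-ibp} proves the integration by parts formula. Section \ref{sec-res} derives the Riccati equation. Assuming Theorem \ref{key}, we treat scales above $1/N$ in Section \ref{sec-local} and the scale $1/N$ in Section \ref{sec-micro}. Theorems \ref{main}, \ref{spacing} and \ref{berry} are proved in Section \ref{sec-end}, and Theorem \ref{key} in Section \ref{sec-key}.

\section{Preliminaries}\label{sec-pre}

\subsection{Waves on the hyperbolic plane}
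We use the disc model with coordinate $y$ and origin $o$, and write $d(y)$ for the distance to $o$. Let $\sG=\mathrm{PSL}_2(\R)$, with Haar measure normalized by $\int_\sG u(\gamma o)\,d\gamma=\int_\H u$. Put $d(\gamma)=d(\gamma o)$. A \emph{test function} is a real $t\in C_c^\infty(\H)$, and $t_\gamma=t\circ\gamma^{-1}$. Fix a dense sequence $t^1,t^2,\dots$ of test functions. Convergence in law of fields $u$ means convergence in law of the sequences $(\ip u{t^a})_a$.

The following facts are standard \cite{Hel84}. Write $E=s(1-s)$ with $\Re s=\frac12$. A \emph{wave} is a solution of $\Delta u=Eu$ on $\H$. Every wave has an expansion in waves $\be_m$, $m\in\mathbb Z$, where $\be_m$ is a real radial function times $e^{im\arg y}$ and $\be_{-m}=\overline{\be_m}$. They are normalized so that $\Phi(y,y')=\sum\be_m(y)\be_{-m}(y')$, with $\Phi(y,y)=1$. The raising operator $L=\partial_{\bar y}-y^2\partial_y$ satisfies $L\be_m=c_m\be_{m+1}$ with $|c_m|=|m+s|$.

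Let $e_1,e_2,\dots$ be the real basis $\be_0,\sqrt2\Re\be_1,\sqrt2\Im\be_1,\dots$. Choose test functions $t_a$ with $\ip{t_a}{e_c}=\delta_{ac}$. We take $t_a$ to be a fixed function supported near $o$, with the angular dependence of $e_a$, multiplied by a constant depending smoothly on $E\in I$. We may assume that these fixed functions occur among the $t^a$.

For a test function $t$, the function $G_0(E+i\eta)t$ and its derivatives are $O(e^{-(1/2+c\eta)d})$, uniformly for $0\le\eta\le1$. The boundary value is
\[G_0^+=G_0(E+i0)=G^r+i\pi\rho\,\Phi,\qquad G^r\text{ real}.\]
An invariant kernel is a function of $\Delta$. In particular,
\begin{equation}\label{tau}
\int_\sG t_\gamma\otimes t'_\gamma\,d\gamma=\tau(\Delta),\qquad\tau(\lambda)=\ip t{\Phi_\lambda t'}.
\end{equation}

Put $\|u\|_*^2=\int_\H e^{-2d}|u|^2$. By interior estimates and Rellich's theorem, for each $\eps'>0$ there are $M$ and $C$ such that
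\begin{equation}\label{compact}
\|u\|_*^2+\|\nabla u\|_*^2\le C\sum_{a\le M}|\ip u{t^a}|^2+\eps'\int_\H e^{-3d/2}\big(|u|^2+|\Delta u|^2\big).
\end{equation}
Note that $e^{-3d/2}$ is integrable on $\H$.

\subsection{Random surfaces}
We give $UX$ its invariant measure of total mass $N$, and write $\E_x$ for the average over $x\in UX$. For $u$ on $X$ put $u^x=u\circ\pi_x$. For a function or tensor $t$ on $\H$, let $t_x$ be its push-forward by $\pi_x$. Thus $\ip u{t_x}=\ip{u^x}t$, and \eqref{tau} also holds on $X$.

We use three known facts.
\begin{enumerate}
\item The systole is less than $\kappa$ with probability $O(\kappa^2)$ \cite{Mir13}.
\item For each $R$, the proportion of $X$ where the injectivity radius is less than $R$ tends to $0$ in probability \cite{Mir13,Mon22}.
\item $\lambda_1>\frac18$ with probability tending to one \cite{WX22}.
\end{enumerate}
Fix a small $\kappa>0$. Choose compact sets $\mathcal K_g\subset\M_g$ of probability $1-O(\kappa^2)-o(1)$, on which the systole is at least $\kappa$ and the convergence in (2) is uniform. Let $D(X)$ be the infimum of the logarithms of the bi-Lipschitz constants of maps from $X$ onto surfaces in $\mathcal K_g$. Put
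\[\varpi=(1-D)_+.\]
This is a Lipschitz function with compact support. On its support the systole is at least $\kappa/e$, and the convergence in (2) is still uniform. All constants may depend on $\kappa$. It suffices to prove our theorems for the measure with density proportional to $\varpi$, since we can then let $\kappa\to0$.

\begin{lemma}\label{locality}
Fix $z\notin[0,\infty)$ and a test function $t$. Let $\chi_R$ be a standard cutoff to the ball of radius $R$. If the injectivity radius at $x$ exceeds $R+1$, then
\[\|G(z)t_x-(\chi_RG_0(z)t)_x\|_{H^2(X)}\]
is bounded by a quantity that is independent of $X$ and tends to $0$ as $R\to\infty$.
\end{lemma}
\begin{proof}
Applying $\Delta-z$ to the difference gives $([\chi_R,\Delta]G_0(z)t)_x$. Its $L^2$ norm tends to $0$ because $G_0(z)t\in H^1(\H)$.
\end{proof}

In particular the \emph{Weyl law} $N^{-1}\#\{j;\lambda_j\in I'\}\to\int_{I'}\rho$ holds uniformly on $\supp\varpi$, for each compact interval $I'\subset(\frac14,\infty)$. The systole bound also gives $\sum_j(1+\lambda_j)^{-2}\prec N$.

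\subsection{The process \texorpdfstring{$\Sine$}{Sine1}}
We use the following classical facts \cite{Meh04}. If $U$ is Haar distributed in $\mathrm U(n)$, then $U^TU$ is a COE matrix, and its eigenangles multiplied by $n/2\pi$ converge to $\Sine$. This process is Pfaffian, with a kernel that tends to $0$ at infinity, so it is ergodic under translations. The probability that $[0,s]$ contains no point has second derivative $p_{\rm GOE}(s)$.

\section{Integration by parts on moduli space}\label{sec-ibp}

Up to a constant factor, the Weil--Petersson metric is the quotient of the $L^2$ metric on the space of hyperbolic metrics $\sigma$ \cite{Tro92}. A tangent vector at $X$ is a traceless, divergence free symmetric $2$-tensor $h$, that is, the real part of a holomorphic quadratic differential. Let $(h_\alpha)$ be an orthonormal basis of the tangent space.

For $x\in UX$ put $\mathsf q_x=x\otimes x-x^\perp\otimes x^\perp$. On $\H$ let $\mu=c\Re(dy^2)$, so that $|\mu|\prec e^{-2d}$. Its push-forward $\mu_x$ is a convergent Poincar\'e series and a tangent vector at $X$. By unfolding and the mean value property, we can choose $c$ so that $(h,\mu_x)_{L^2}=(h,\mathsf q_x)$ for all $h$. Hence
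\begin{equation}\label{bergman}
\mu_x=\sum_\alpha(h_\alpha,\mathsf q_x)h_\alpha.
\end{equation}

Let $\Theta(X,x)$ be a smooth function that is invariant under orientation preserving isometries. Let $\partial_h\Theta$ be its derivative along a path of hyperbolic metrics with $\dot\sigma=h$, where $x$ moves in its fibre by $\dot x=-\frac12hx$. Put
\[\delta\Theta(X,x)=\partial_{\mu_x}\Theta(X,x),\qquad|\nabla\Theta|=\sup_{\|h\|_\infty\le1}|\partial_h\Theta|.\]
Note that $|\nabla\varpi|\prec1$ almost everywhere.

\begin{proposition}\label{div}
Let $V=\int_{UX}\Theta\,\mu_x\,dx$. Then $\|V\|_\infty\prec\sup_x|\Theta|$, and uniformly on $\supp\varpi$,
\[\dv V=\int_{UX}\delta\Theta\,dx+o(N)\sup_x|\Theta|.\]
\end{proposition}
\begin{proof}
The first claim holds because $|\mu|$ is integrable. Let $\mathsf s$ be the average of $\Theta(x)\mathsf q_x$ over the fibres of $UX$. By \eqref{bergman}, $V$ is the orthogonal projection of $\mathsf s$ to the tangent space. Hence $\mathsf s=V+(\mathcal L_Y\sigma)^\circ$ for a vector field $Y$, where $\circ$ denotes the traceless part.

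Let $D_h$ be the ordinary derivative of a tensor depending on $\sigma$. The Levi-Civita connection of the $L^2$ metric is
\[\nabla_hk=D_hk-\tfrac12(hk+kh)+\tfrac14\big((\tr h)k+(\tr k)h-(h,k)\sigma\big).\]
In dimension two, $hk+kh$ is a multiple of $\sigma$ when $h$ and $k$ are traceless. Therefore $\dv V=\sum(D_{h_\alpha}V,h_\alpha)_{L^2}$. For the same reason $\partial_h\mathsf q_x$ is a multiple of $\sigma$. So \eqref{bergman} gives $\sum(D_{h_\alpha}\mathsf s,h_\alpha)_{L^2}=\int\delta\Theta\,dx$.

Since $h$ is orthogonal to Lie derivatives of $\sigma$ and to multiples of $\sigma$,
\[\big(D_h(\mathcal L_Y\sigma)^\circ,h\big)_{L^2}=\int_X\big(\mathcal L_Yh-(\dv Y)h,h\big)=\frac12\int_XY|h|^2=-\frac12\int_X|h|^2\dv Y.\]
Thus $\dv V=\int\delta\Theta\,dx+\frac12\int_X\mathcal B\dv Y$, where $\mathcal B=\sum|h_\alpha|^2$. By \eqref{bergman}, $\mathcal B(p)$ is the average of $(\mu_x,\mathsf q_x)$ over the fibre at $p$. So it equals a universal constant $\mathcal B_0$ plus $O(\sum e^{-2\ell})$, where $\ell$ runs over the lengths of the geodesic loops at $p$. Hence $\|\mathcal B-\mathcal B_0\|=o(\sqrt N)$ on $\supp\varpi$.

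Finally, $\int\dv Y=0$, and Bochner's formula gives
\[\|\dv Y\|^2\le2\|\nabla Y\|^2+2\|Y\|^2=\|(\mathcal L_Y\sigma)^\circ\|^2\le\|\mathsf s\|^2\prec N\sup|\Theta|^2.\]
The Cauchy--Schwarz inequality completes the proof.
\end{proof}

We record the first variations. The area form is stationary, and
\[\partial_h\Delta=B_h,\qquad B_hu=h^{ij}\nabla_i\nabla_ju,\qquad\partial_hG=-GB_hG.\]
Moreover $\partial_ht_x=(\xi t)_x$. Here $\xi$ is the vector field on $\H$ such that $\mathcal L_\xi\sigma_\H=\pi_x^*h$, $\xi(o)=0$, and $\nabla\xi(o)$ is symmetric. It is divergence free, and on a ball it is bounded in terms of $|\pi_x^*h|$ on a slightly larger ball. If $h=\mu_x$ and the injectivity radius at $x$ tends to infinity, then $\xi$ tends to the field $\xi_0$ associated with $\mu$.

For functions on $\H$ define
\[\sB(u,u')=\ip u{B_\mu u'}=-\int_\H\mu(\nabla u,\nabla u').\]
With $u=(Gt_x)^x$ and $u'=(Gt'_x)^x$, unfolding gives
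\begin{equation}\label{dG}
\delta\ip{t_x}{Gt'_x}=\ip{\xi t}{u'}+\ip u{\xi t'}-\sB(u,u').
\end{equation}

\section{The resolvent and its variation}\label{sec-res}

In Sections \ref{sec-res}--\ref{sec-end}, the expectation $\E$ refers to $X$ with density proportional to $\varpi$, an independent uniform $E\in I$, and a uniform $x\in UX$. It also denotes expectation for limit laws. For the use of a random energy to study random Herglotz functions, compare \cite{AW15}.

\subsection{A priori bounds}
Fix test functions $t'_1,\dots,t'_n$ independent of $E$. Let $\sT:\C^n\to L^2(X)$ send the standard basis to the functions $(t'_a)_x$. Put
\[\mathsf M(z)=\sT^*G(z)\sT,\qquad u_a=\big(G(z)(t'_a)_x\big)^x.\]
For $y\in\H$, let $b_y$ be a small radial bump of fixed shape centered at $y$. Let $v=(b_y)_x$, and define the Herglotz function
\[\fh_y(z)=\ip v{(\Delta-i\sT\sT^*-z)^{-1}v}.\]

\begin{lemma}\label{apriori}
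Let $z=E+i\eta$, with $E$ in a neighborhood of $I$ and $0<\eta\le1$. Uniformly in $X\in\supp\varpi$, $x$ and $y$:
\begin{enumerate}
\item the set of $E$ with $\sup_\eta|\mathsf M|>A$ has measure $\prec1/A$;
\item $(1+|\mathsf M|)^{-2}|u_a(y)|^2\prec1+\Im\fh_y$;
\item $\int\sup_\eta(1+|\mathsf M|)^{-2}|u_a(y)|^2\,dE\prec1$.
\end{enumerate}
\end{lemma}
\begin{proof}
The entries of $\mathsf M$ are Cauchy transforms of measures of bounded total variation. So (1) is the weak type inequality for their maximal functions \cite{Gar07}.

The rest is Kato's smoothness argument \cite{Kat66}. Let $G^\sT=(\Delta-i\sT\sT^*-z)^{-1}$, and put $\mathbf y=\sT^*G^\sT v=(1-i\mathsf M)^{-1}\sT^*Gv$. Then
\[\Im\fh_y=|\mathbf y|^2+\eta\|G^\sT v\|^2,\qquad\int_\R\Im\fh_y\,dE\le\pi\|v\|^2\prec1.\]
So $\mathbf y$ is bounded in the Hardy space $H^2$, and its maximal function is bounded in $L^2(dE)$. Since $(\Delta-z)u_a$ is bounded, the mean value formula gives $|u_a(y)|\prec1+|\ip{u_a}{b_y}|$. The numbers $\ip{u_a}{b_y}$ are the entries of $\sT^*Gv$, so (2) and (3) follow.
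\end{proof}

By \eqref{dG} and interior estimates,
\begin{equation}\label{dM}
|\delta\mathsf M|\prec1+\sum_a\big(\|u_a\|_*^2+\|\nabla u_a\|_*^2\big)\prec1+\sum_a\int_\H e^{-3d/2}|u_a|^2.
\end{equation}
Thus $\delta\mathsf M$ is bounded in $L^1$ on each event $\{|\mathsf M|\le A\}$.

\subsection{Limits of the resolvent}
We will need to choose the scale $\eta$ at random. A \emph{sampling} consists of finitely many scales $\eta_k>0$ and smooth weights $\omega_k(X,E)\ge0$ with $\sum\omega_k\le1$. One draws $(X,E,x,k)$ with density proportional to $\omega_k$. The sampling is \emph{admissible} if
\[\max_k\eta_k\to0,\qquad\liminf\E\sum_k\omega_k>0,\qquad\E\sum_k|\nabla\omega_k|=o(N).\]
A single scale tending to $0$, with weight $1$, is admissible.

Let $\Theta(X,x,E,k)$ be uniformly bounded. Apply Proposition \ref{div} and the divergence theorem to the fields $\varpi\omega_k\E_x[\Theta\mu_x]$, and sum over $k$. Since $\|\E_x[\Theta\mu_x]\|_\infty\prec1/N$, for an admissible sampling we obtain
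\begin{equation}\label{SD}
\E_\omega\,\delta\Theta\to0.
\end{equation}

Put $z=E+\eta_kw$, where $w=i$; for a single scale we allow any $w$ with $\Im w>0$. On balls smaller than the injectivity radius at $x$, the difference of the lifted kernel of $G(z)$ and the kernel of $G_0(z)$ is a smooth solution of $(\Delta-z)u=0$ in each variable. By the mean value formula and Lemma \ref{apriori}(1), its values have bounded moments of order $\frac12$. Interior estimates hold in $L^p$ for every $p>0$, so this difference is tight in $C^\infty_{\rm loc}$.

Hence, along a subsequence, the lifted kernel converges in law, jointly with $E$, to
\[G^r+\pi\rho\,W.\]
Here $W=W(w)$ is a random symmetric kernel that is a wave in each variable, and its law is $\sG$-invariant. We write $W=\sum W_{ac}\,e_a\otimes e_c$ and $W_a=\sum_cW_{ca}e_c$. The case $G=G_0^+$ corresponds to $W=i\,\Id$. Before the limit, $W_{ac}$ will mean $(\ip{(t_a)_x}{G(t_c)_x}-\ip{t_a}{G^rt_c})/\pi\rho$.

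By Lemma \ref{apriori}(3), the part of the integral in \eqref{dG} outside a large ball is small in probability. So $\delta W_{ac}$ converges in law together with $W$. Put $\sB_{ac}=\sB(e_a,e_c)$.

\begin{proposition}\label{riccati}
There is a real antisymmetric banded matrix $\sA$, depending only on $E$, such that in the limit
\[\delta W_{ac}=(\sA W-W\sA)_{ac}-\pi\rho\big(\sB(W_a,W_c)+\sB_{ac}\big).\]
\end{proposition}
\begin{proof}
Substitute $u=G^rt_a+\pi\rho W_a$ and $u'=G^rt_c+\pi\rho W_c$ in \eqref{dG}. This gives
\[\delta W_{ac}=C_{ac}+(\sA W+W\sA^T)_{ac}-\pi\rho\,\sB(W_a,W_c),\]
where $C_{ac}$ is a real constant and $\sA_{ac}=\ip{\xi_0t_a-B_\mu G^rt_a}{e_c}$. Both $\mu$ and $\xi_0$ have angular modes $\pm2$ only, so $\sA$ and $\sB$ are banded.

On $\H$ we have $B_\mu=[\xi_0,\Delta]$. Hence the right side of \eqref{dG} vanishes for $\xi=\xi_0$, $u=G_0(z)t$ and $u'=G_0(z)t'$. Indeed, this follows by integration by parts when $z$ is very negative, and for other $z$ by analytic continuation. So the displayed expression vanishes at $W=i\,\Id$. Its imaginary part gives $\sA+\sA^T=0$, and its real part gives $C=-\pi\rho\sB$.
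\end{proof}

\begin{lemma}\label{closable}
Let $\Upsilon$ be a smooth real function of $E$ and of finitely many entries of $W(i)$. If $\Upsilon=0$ almost surely in the limit, then $\delta\Upsilon=0$ almost surely in the limit.
\end{lemma}
\begin{proof}
After multiplying by a cutoff, we may assume that $\Upsilon$ has compact support. Fix $\eps'>0$ and take any $M$ large enough for \eqref{compact}. Let $p$, with $|p|\le1$, be a smooth compactly supported function of $E$ and of the matrix $\mathsf M$ formed with $t^1,\dots,t^M$. By \eqref{compact}, \eqref{dM} and Lemma \ref{apriori}(3), on $\supp p$ we have $|\delta\Upsilon|\le C_p+\eps'Y$. Here $\E_\omega Y$ is bounded independently of $p$ and $\eps'$. Also $\delta p$ is bounded in $L^1$.

Apply \eqref{SD} to $\Theta=\theta p\sin(\Upsilon/\theta)$, where $\theta>0$. We have
\[\delta\Theta=p\cos(\Upsilon/\theta)\,\delta\Upsilon+\theta\sin(\Upsilon/\theta)\,\delta p.\]
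Let $g\to\infty$ and then $\theta\to0$. This gives $|\E[p\,\delta\Upsilon]|\prec\eps'$ in the limit. The limit variable $\delta\Upsilon$ is integrable and is a function of $E$ and $W$. Since $M$ and $p$ are arbitrary, $\E|\delta\Upsilon|\prec\eps'$.
\end{proof}

\subsection{The matrix \texorpdfstring{$\sB$}{B}}
The form $\sB$ is a nonzero multiple of $\sB^++\sB^-$, where
\[\sB^+(u,u')=\int(1-|y|^2)^2\,\partial_yu\,\partial_yu'\]
with respect to Lebesgue measure, and $\sB^-$ is the conjugate form. Rotation by $\pi/4$ multiplies $\sB^\pm$ by opposite factors $i$ and $-i$. As an operator, $\sB^+\be_m=\alpha_m\be_{m-2}$ with $\alpha_m=\sB^+(\be_m,\be_{2-m})=\alpha_{2-m}$, and $\sB^-$ is its adjoint.

The function $\partial_y\be_1$ is real and radial, so $\alpha_1>0$. The Beltrami differential $(1-|y|^2)^2d\bar y/dy$ is annihilated by $L$. Hence $\sB^+(L\be_m,\be_{1-m})+\sB^+(\be_m,L\be_{1-m})=0$, which gives
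\[|\alpha_{m+1}|\,|m+s|=|\alpha_m|\,|m-2+s|.\]
So all $\alpha_m$ are nonzero, and $d_m=|\alpha_m|^2$ is a strictly decreasing function of $|m-1|$.

\begin{lemma}\label{algebra}
\begin{enumerate}
\item If a random wave $U$ has a $\sG$-invariant law and $\sB(U,e_a)=0$ for all $a$, then $U=0$.
\item Let $Z$ be a random real symmetric kernel that is a wave in each variable and has a $\sG$-invariant law. If $\sB Z+Z\sB$ is almost surely a multiple of $\Id$, then $Z=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
By rotation invariance the hypotheses hold for $\sB^+$ and $\sB^-$ separately. This proves (1). For (2), write $\sB^\pm Z+Z\sB^\pm=c^\pm\Id$. Then
\[[\sB^-\sB^+,Z]=c^+\sB^--c^-\sB^+,\qquad\sB^-\sB^+=\operatorname{diag}(d_m).\]
Since $d_0=d_2$, the entries $(0,2)$ and $(2,0)$ give $c^\pm=0$. So $Z$ commutes with $\operatorname{diag}(d_m)$ and with $\sB^+\sB^-=\operatorname{diag}(d_{m+2})$. These two matrices together separate the indices, so $Z$ is diagonal in the basis $(\be_m)$.

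This means that the kernel $Z$ is invariant under rotations about $o$. By invariance of the law, it is also invariant under rotations about a second point, and hence under $\sG$. So $Z$ is a multiple of $\Id$, and $\sB^+Z+Z\sB^+=0$ forces $Z=0$.
\end{proof}

\section{A local law above the level spacing}\label{sec-local}

In this section $W=W(i)$. For a scale $\eta_k$ define, before the limit,
\[\Lambda_k(X,E)=\E_x\frac{\Im W_{11}}{1+\Im W_{11}}.\]

\begin{proposition}\label{dichotomy}
Consider an admissible sampling with $N\min\eta_k\to\infty$. In the limit, almost surely either $W=i\,\Id$ and $\Lambda_k=\frac12$, or $\Im W=0$ and $\Lambda_k=0$.
\end{proposition}
\begin{proof}
Let $\eps_g=(\max\eta_k)^{1/3}$ and $z=E+i\eta_k$. With independent standard Gaussians $\zeta_j$, put
\[\phi=\sum_{|\lambda_j-E|\le\eps_g}\zeta_j\Big(\Im\frac1{\lambda_j-z}\Big)^{1/2}\varphi_j.\]
By the Weyl law and the weak type maximal inequality, $\|\phi\|^2/N$ is tight. Given $(X,E,k,x)$, the variable $\ip\phi{t_x}$ is Gaussian with variance $Q_x(t)+o(1)$, where $Q_x(t)=\Im\ip{t_x}{G(z)t_x}$. The function $\zeta\mapsto\E_x\cos\ip\phi{t_x}$ has Lipschitz constant $\prec(N\eta_k)^{-1/2}$. So it concentrates at $\E_xe^{-Q_x(t)/2}$.

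The law of $(X,E)$ has bounded density. We may therefore apply Theorem \ref{key} for each $E$ and integrate over $E$. This gives a tight random variable $q\ge0$, independent of $x$ and $t$, such that
\[\E_xe^{-Q_x(t)/2}-e^{-\pi\rho q\ip t{\Phi t}/2}\to0\]
in probability for each $t$. Comparing $t$ with $\sqrt2t$ shows that the variance of $e^{-Q_x(t)/2}$ over $x$ tends to $0$. Hence in the limit $W=Z+iq\,\Id$ with $Z$ real, and $\Lambda_k=q/(1+q)$.

Apply Lemma \ref{closable} to $\Im W_{ac}-\delta_{ac}\Im W_{11}$. It shows that
\[\Im\delta W=-\pi\rho q(\sB Z+Z\sB)\]
is a multiple of $\Id$. Condition on $E$ and on the invariant event $\{q>0\}$. Lemma \ref{algebra}(2) gives $Z=0$ on this event.

Now $\Im W_{11}\Re W_{ac}$ vanishes almost surely. On $\{q>0\}$, Lemma \ref{closable} gives $0=\Re\delta W=-\pi\rho(1-q^2)\sB$. Since $\sB\ne0$, we get $q=1$ there.
\end{proof}

\begin{theorem}\label{local}
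Let $K_g\to\infty$ with $K_g\le\sqrt N$. At the single scale $\eta=K_g/N$, every limit satisfies $W=i\,\Id$ almost surely.
\end{theorem}
\begin{proof}
Let $\eta_k=2^kK_g/N$ for $0\le k\le k_g$. By Lemma \ref{locality}, we can choose $k_g$ so that $\eta_{k_g}\to0$ and $\Lambda_{k_g}\to\frac12$ in probability. Take a smooth $\chi\ge0$ with compact support in $(0,\frac12)$ and equal to $1$ on $[\frac18,\frac38]$. Put
\[\omega_k=\frac{\chi(\Lambda_k)}{1+\sum_l\chi(\Lambda_l)}.\]
The first variation formulas and the identity $\eta\|Gt_x\|^2=\Im\ip{t_x}{Gt_x}$ give, with $t=t_1$,
\[|\nabla\Lambda_k|\prec1+\E_x\|Gt_x\|_{H^1}^2\prec1+\eta_k^{-1}\E_x\Im\ip{t_x}{Gt_x}.\]
The last average has bounded integral over $E\in I$. Hence
\[\E\sum_k|\nabla\omega_k|\prec\sum_k\eta_k^{-1}\prec N/K_g=o(N).\]

If $\E\sum\omega_k$ did not tend to $0$, this sampling would be admissible along a subsequence. Under it $\Lambda_k\in\supp\chi$, which contradicts Proposition \ref{dichotomy}. So with probability tending to one, no $\Lambda_k$ lies in $[\frac18,\frac38]$.

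Doubling $\eta$ changes $\Im W_{11}$ by a factor of at most $2$. Hence $|\Lambda_{k+1}-\Lambda_k|\le\frac14\log2<\frac14$. Descending from $k_g$, we get $\Lambda_0>\frac38$ with probability tending to one. Now apply Proposition \ref{dichotomy} to the single scale $\eta_0$.
\end{proof}

\section{The limit at the level spacing}\label{sec-micro}

Now take $z=E+w/N$. Put
\[r_j=N(\lambda_j-E),\qquad\psi_j=\sqrt N\varphi_j^x.\]
By the Weyl law the marked points $(r_j,\psi_j)$ are tight. Pass to a subsequence along which they converge in law, jointly with $E$ and with the function $w\mapsto W(w)$. The finite blocks of $W$ are matrix Herglotz functions, so their convergence is locally uniform in $w$.

Given $E$, the limit law is invariant under simultaneous real translations of $w$ and the $r_j$. Theorem \ref{local} and a diagonal argument give
\begin{equation}\label{infty}
W(iK)\to i\,\Id\quad\text{entrywise in probability as }K\to\infty.
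\end{equation}
So the Herglotz representation of $W$ has no linear term, and
\begin{equation}\label{herglotz}
W(w)-W(w')=\frac1{\pi\rho}\sum_j\Big(\frac1{r_j-w}-\frac1{r_j-w'}\Big)\psi_j\otimes\psi_j.
\end{equation}

\subsection{No mass is lost}
\begin{lemma}\label{UI}
Let $\fh(z)=\ip{t_x}{(\Delta-i\sT\sT^*-z)^{-1}t_x}$, where $t$ is a test function and $\sT$ may be zero. For fixed $w$, the variables $\Im\fh(E+w/N)$ are uniformly integrable as $g\to\infty$.
\end{lemma}
\begin{proof}
The function $\fh$ is a continuous function of finitely many matrix elements of $G$. So it converges in law to a Herglotz function $\fh_\infty(w)$. Let $\fh_0$ be the analogous function for $\H$. By \eqref{infty}, $\fh_\infty(iK)\to\fh_0(E+i0)$ in probability.

The function $\E\Im\fh_\infty(w)$ is harmonic, bounded and independent of $\Re w$. Hence it is constant, and by Fatou's lemma it is at least $\E\Im\fh_0(E+i0)$. On the other hand, by Lemma \ref{locality} the average of $\fh$ over $(X,x)$ converges to $\fh_0$ at each fixed $z$. So the representing measures converge vaguely, and
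\[\E\Im\fh(E+w/N)\to\E\Im\fh_0(E+i0).\]
Nonnegative variables that converge in law without loss of expectation are uniformly integrable.
\end{proof}

\begin{proposition}\label{marks}
Given $E$, the limit points $r_j$ have intensity $\rho$. Given $E$ and the points, the $\psi_j$ are independent with law $\nu_{E,1}$.

Before the limit, for each $L$ the number of $j$ with $|r_j|\le L$ is uniformly integrable. The distance from the local law of $(\sqrt N\varphi_j)_{|r_j|\le L}$ to $\nu_{E,\Id}$ tends to $0$ in probability over $(X,E)$.
\end{proposition}
\begin{proof}
By Theorem \ref{key}, this local law is asymptotically $\nu_{E,\Sigma}$, for a matrix $\Sigma$ depending on $(X,E)$. Take $t$ with $\ip t{\Phi_Et}>0$ on $I$. Then
\[\sum_{|r_j|\le L}\ip{\psi_j}t^2\le(L^2+1)\Im\ip{t_x}{G(E+i/N)t_x}.\]
The right side is uniformly integrable by Lemma \ref{UI}. By \eqref{tau},
\[\E_x\ip{\psi_j}t\ip{\psi_k}t=\delta_{jk}\ip t{\Phi_{\lambda_j}t}.\]
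So second moments pass to the limit, and $\Sigma\to\Id$. Averaging over $x$ shows that the number of points is uniformly integrable too. The Weyl law then gives the intensity.
\end{proof}

\subsection{Unitary invariance}
Let $n\ge3$ be odd. Let $W^{(n)}$, $\sA^{(n)}$ and $\sB^{(n)}$ be the upper left $n\times n$ blocks, and put
\[S=(W^{(n)}-i)(W^{(n)}+i)^{-1}.\]

\begin{proposition}\label{unitary}
Given $E$, the law of the function $w\mapsto S(w)$ is invariant under $S\mapsto U^TSU$, for every $U\in\mathrm U(n)$.
\end{proposition}
\begin{proof}
Let $F$ be a smooth compactly supported function of $E$ and of $W^{(n)}(w_1),\dots,W^{(n)}(w_k)$. By \eqref{dM}, Lemma \ref{apriori}(2) and Lemma \ref{UI}, the variables $\delta F$ are uniformly integrable. So \eqref{SD} gives $\E\,\delta F=0$ in the limit. From now on we condition on $E$.

Write $\psi_j=\sum\psi_{j,a}e_a$. Given the points, the coefficients $\psi_{j,a}$ are independent standard Gaussians. Let $\mathcal F_n$ be generated by the points and the coefficients with $a\le n$. By \eqref{infty} and \eqref{herglotz}, $W^{(n)}$ is $\mathcal F_n$-measurable, its imaginary part is positive definite, and its law is invariant under conjugation by $\mathrm O(n)$. For $a\le n<c$ the same formulas give
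\[W_{ac}(w)=\frac1{\pi\rho}\sum_j\frac{\psi_{j,a}\psi_{j,c}}{r_j-w}.\]
Given $\mathcal F_n$, these entries are centered Gaussians, independent for distinct $c$, and
\begin{equation}\label{cov}
\E[W_{ac}(w)W_{a'c}(w)\mid\mathcal F_n]=\frac1{\pi\rho}\,\partial_wW_{aa'}(w).
\end{equation}
Since $\sB_{cc}=0$ for $c>3$, Proposition \ref{riccati} yields
\[\E[\delta W^{(n)}\mid\mathcal F_n]=[\sA^{(n)},W^{(n)}]-\pi\rho\big(W^{(n)}\sB^{(n)}W^{(n)}+\sB^{(n)}\big).\]
The commutator contributes nothing to $\E\,\delta F$, by orthogonal invariance.

For real symmetric $C$, let $\mathcal D_C$ be the vector field $W\mapsto WCW+C$, acting on all the $W^{(n)}(w_l)$ at once. In terms of $S$ it is $S\mapsto i(CS+SC)$. So it is complete, with flow $S\mapsto e^{i\theta C}Se^{i\theta C}$. We have shown that $\E\mathcal D_CF=0$ for $C=\sB^{(n)}$. This matrix is nonzero and traceless, so its orthogonal conjugates span all traceless symmetric matrices. Hence the flow of $\mathcal D_C$ preserves the law whenever $\tr C=0$.

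For general $C$, apply this with $n+2$ in place of $n$ to the matrix $C\oplus\operatorname{diag}(-\tr C,0)$, and differentiate $\E F$ along the flow. The derivative of $F$ is integrable by \eqref{cov}, which also gives
\[\E\mathcal D_CF=\frac{\tr C}{\pi\rho}\,\frac d{dr}\Big|_{r=0}\E F\big(W^{(n)}(w_1+r),\dots,W^{(n)}(w_k+r)\big).\]
The right side is zero by translation invariance. The matrices $e^{iC}$ generate $\mathrm U(n)$, so the proof is complete.
\end{proof}

\section{Proofs of Theorems \ref{main}, \ref{spacing} and \ref{berry}}\label{sec-end}

\subsection{Comparison with the circular ensemble}
Condition on $E$, and multiply $w$ and the $r_j$ by $\rho$. This reduces us to the case $\rho=1$. The matrix $Q$ below is the time delay matrix of chaotic scattering theory (see \cite{BFB97}).

\begin{proposition}\label{sine}
The points $(r_j)$ form the process $\Sine$.
\end{proposition}
\begin{proof}
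By \eqref{herglotz}, $S$ extends analytically to real $r$, where it is unitary and symmetric. It has eigenvalue $1$ exactly at the points $r_j$, with multiplicity the rank of the residue of $W^{(n)}$. The symmetric unitary matrices for which $1$ is a multiple eigenvalue form a set of codimension three. So a smooth curve $U^TS(r)U$ avoids this set for almost every $U$. By Proposition \ref{unitary}, the points $r_j$ are therefore distinct. At $r_j$, the eigenangle that crosses $0$ has velocity
\begin{equation}\label{velocity}
2\pi\Big/\sum_{a\le n}\psi_{j,a}^2.
\end{equation}

Lift the curve $S$ horizontally from $\mathrm U(n)/\mathrm O(n)$ to $\mathrm U(n)$. That is, write $S=R^TR$ with $R'=\frac i2QR$ and $Q(r)$ real symmetric. Since $S$ is a contraction in the upper half plane, $Q\ge0$. Replacing $R$ by $RU$ leaves $Q$ unchanged. So by Proposition \ref{unitary} we may assume that $R(0)$ is Haar distributed and independent of the function $Q$.

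If $Sv=e^{i\theta}v$ with $v$ a real unit vector, then $u=e^{-i\theta/2}Rv$ is a real unit vector and $\theta'=u^TQu$. For a uniformly chosen eigenvector, $u$ is uniform on the sphere and independent of $Q$. This follows from the left $\mathrm O(n)$-invariance of Haar measure.

The law of $S$ is invariant under multiplication by $e^{i\alpha}$. Averaging over $\alpha$ and using the area formula, we get for any bounded interval $I'$ and any $f\ge0$,
\begin{equation}\label{rice}
\E\sum_{r_j\in I'}f(\theta'(r_j))=\frac n{2\pi}\int_{I'}\E\big[u^TQu\,f(u^TQu)\big]\,dr.
\end{equation}
Take $f(t)=1$ and $f(t)=t$. By \eqref{velocity}, the left sides are $|I'|$ and $2\pi|I'|/(n-2)$. Hence
\[\int_{I'}\E\,(n\,u^TQu-2\pi)^2\,dr=\frac{8\pi^2|I'|}{n-2}.\]
Given $Q$, the variable $n\,u^TQu$ has mean $\tr Q$ and variance $\frac{2n}{n+2}\|Q-\frac{\tr Q}n\|_{HS}^2$. Therefore
\begin{equation}\label{Qsmall}
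\int_{I'}\E\Big[(\tr Q-2\pi)^2+\big\|Q-\tfrac{2\pi}n\big\|_{HS}^2\Big]\,dr\prec\frac{|I'|}n.
\end{equation}

For $0\le s\le1$, let $R_s$ solve
\[R_s'=\tfrac i2\big(sQ+(1-s)\tfrac{2\pi}n\big)R_s,\qquad R_s(0)=R(0),\]
and put $S_s=R_s^TR_s$. Then $S_1=S$, while $S_0(r)=e^{2\pi ir/n}S(0)$ with $S(0)$ a COE matrix. Fix $r_0$. Let $\mathcal N_s$ be the number of $r$ between $0$ and $r_0$ at which $S_s(r)$ has eigenvalue $1$, counted with multiplicity. All crossings have positive velocity. So $\mathcal N_0=\mathcal N_1$ unless $S_s(r_0)$ has eigenvalue $1$ for some $s$.

By Duhamel's formula, $\partial_sR_s(r_0)=\frac i2H_sR_s(r_0)$, where $H_s$ is an integral from $0$ to $r_0$ of unitary conjugates of $Q(r)-\frac{2\pi}n$. Hence $\partial_sS_s=iR_s^T(\Re H_s)R_s$ at $r_0$. Given $Q$, the matrix $H_s$ is fixed and $R_s(r_0)$ is Haar distributed. As in \eqref{rice}, the expected number of $s$ for which $S_s(r_0)$ has eigenvalue $1$ is
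\[\frac n{2\pi}\int_0^1\E|u^T(\Re H_s)u|\,ds\prec\int_0^1\E\big[|\tr H_s|+\|H_s\|_{HS}\big]\,ds\prec\frac{|r_0|}{\sqrt n}.\]
The last step uses \eqref{Qsmall}.

Thus, at any finite set of points $r_0$, the counting function of $(r_j)$ agrees with that of the rescaled COE eigenangles with probability $1-O(n^{-1/2})$. Let $n\to\infty$.
\end{proof}

\subsection{Endgame for the proofs}
\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{sine}, $\Xi_{X,E}$ converges in law to $\Sine$ when $X$ and $E$ are both random. Let $P_X$ be its law given $X$. The random measures $P_X$ are tight, because their means converge.

Translating the configuration by $r$ amounts to replacing $E$ by $E+r/(N\rho(E))$, up to a dilation by $1+o(1)$. This changes the law of $E$ by $o(1)$ in total variation. So every limit of $P_X$ is almost surely translation invariant, and its mean is the law of $\Sine$. That law is ergodic, so the limit equals it almost surely.
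\end{proof}

\begin{proof}[Proof of Theorem \ref{spacing}]
By subdividing $I$, Theorem \ref{main} also holds when $E$ has density proportional to $\rho$. Let $m_X$ be the empirical law of the numbers $N\rho(\lambda_j)(\lambda_{j+1}-\lambda_j)$ for $\lambda_j\in I$. By the Weyl law, the probability over $E$ that $\Xi_{X,E}$ has no point in $[0,s]$ is
\[\int(t-s)_+\,dm_X(t)+o(1).\]
These convex functions of $s$ therefore converge in probability to the gap probability of $\Sine$. So their first derivatives converge, which is the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{berry}]
Fix a large $L$. Only $O(JN/L)$ of the indices with $\lambda_j\in I$ have $\lambda_{j+J-1}-\lambda_j>L/2N$. Call $E$ \emph{bad} if some $J$ orthonormal eigenfunctions with eigenvalues within $L/N$ of $E$ violate the conclusion. By Proposition \ref{marks}, $E$ is bad with probability $o(1)$.

If one of the remaining indices $j$ violates the conclusion, then every $E\in I$ within $L/2N$ of $\lambda_j$ is bad. The number of such $j$ is therefore
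\[\prec\frac NL\int_{E\text{ bad}}\#\{j;\ |\lambda_j-E|\le L/N\}\,dE.\]
By the uniform integrability in Proposition \ref{marks}, this has expectation $o(N)$. Let $L\to\infty$.
\end{proof}

\section{A Gaussian limit for approximate eigenfunctions}\label{sec-key}

In this section we prove Theorem \ref{key}, using only Sections \ref{sec-pre} and \ref{sec-ibp} and Lemma \ref{algebra}(1). The energy $E$ is fixed, and we write $\nu_\Sigma=\nu_{E,\Sigma}$. Let $F$ be a smooth compactly supported function of the components of $\ip\phi{t^1},\dots,\ip\phi{t^M}$. Put $F^*=\max\{0,\sup_\Sigma\nu_\Sigma(F)\}$.

\begin{proposition}\label{linear}
Let $\theta>0$. The probability that some $\phi_0$ as in Theorem \ref{key} satisfies $\E_xF(\phi_0^x)>F^*+3\theta$ tends to $0$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{key} assuming Proposition \ref{linear}]
Use a countable dense family of $F$ and a diagonal argument. This gives sets $\mathcal A_g$ of probability tending to one, on which $\lambda_1>\frac18$, such that every limit law $\nu$ satisfies $\nu(F)\le F^*$ for all $F$.

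For large $M$, the marginals of the $\nu_\Sigma$ together with the zero measure form a vaguely compact set. By the Hahn--Banach theorem, each finite dimensional marginal of $\nu$ is a mixture of marginals of the $\nu_\Sigma$. Second moments are bounded, so the mixing measures are tight, and $\nu$ itself is a mixture of the $\nu_\Sigma$.

The bound on $\lambda_1$ gives a uniform spectral gap for averaging over unit balls. This passes to the limit for bounded continuous local functions, so $\nu$ is $\sG$-ergodic. Hence the mixture is trivial.
\end{proof}

\noindent\textbf{Strategy on the proof of Proposition \ref{linear}.}
We tilt a Gaussian field with spectral width $\eta$ towards large values of $F$. If the proposition fails, the tilt succeeds at an entropy cost of only $O(\eta N)$. We show that integration by parts survives such a tilt, in the following weak form: a local quantity that tends to zero has a derivative that cannot tend to a nonzero limit. One suitable quantity then yields Stein's equation. This use of entropy is in the spirit of \cite{GPV88}.

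Suppose that the probability in Proposition \ref{linear} is at least $c>0$ along a subsequence. Choose $\kappa$ so small that $\Prob(\mathcal K_g)\ge1-c/2$. Let $\eta=\eta_g\to0$ so slowly that $\eps_g=o(\eta)$, $\eta N\to\infty$, and the countably many uses of Lemma \ref{locality} and the Weyl law below are valid at $z=E+i\eta$. In this section $G=G(E+i\eta)$.

\subsection{The tilted measure}
Let $\zeta$ be $\R^J$-valued white noise on $X$. For constants $\sigma_0,K>0$ put
\[\phi=-i\sigma_0\sqrt\eta\,G\zeta,\qquad\phi_R=\Re\phi=\sigma_0\sqrt\eta\,(\Im G)\zeta,\]
\[\Psi=\int_{UX}F(\phi_R^x)\,dx,\qquad\beta=K\eta,\qquad n=\lceil\sqrt\eta\,N\rceil.\]
Let $\widetilde\E$ refer to the law of $(X,\zeta)$ with density $\varpi^ne^{\beta\Psi}/\mathcal Z$ relative to $\Prob$ and white noise, together with a uniform $x$. Here $\mathcal Z$ is the normalizing constant.

\begin{lemma}\label{tilt}
For small $\sigma_0$ and large $K$, we have $\widetilde\E F(\phi_R^x)\ge F^*+\theta$ and
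\[\widetilde\E\varpi^{-1}\prec1,\qquad\widetilde\E\|\phi\|^2\prec N,\qquad\widetilde\E\|(\Delta-E)(\Delta+1)^{-1}\phi\|^2\prec\eta N.\]
\end{lemma}
\begin{proof}
By the Weyl law, $\eta\|G\|_{HS}^2\prec N$ on $\supp\varpi$. Suppose that $X\in\mathcal K_g$ carries a function $\phi_0$ as in Proposition \ref{linear}. Shifting $\zeta$ by $\sqrt\eta\,\phi_0/\sigma_0$ shifts $\phi_R$ by $\phi_0$, up to an error $o(\sqrt N)$ in $L^2$. For small $\sigma_0$, the mean of $\Psi$ after the shift is at least $N(F^*+2\theta)$. The Cameron--Martin formula and Jensen's inequality give
\[\log\E_\zeta e^{\beta\Psi}\ge\beta N(F^*+2\theta)-\frac{C\eta N}{2\sigma_0^2}.\]
Such $X$ have probability at least $c/2$. So for large $K$ we get $\mathcal Z\ge e^{\beta N(F^*+\theta)}$.

Let $\mathcal H$ be the relative entropy of the tilted law. Then
\[0\le\mathcal H\le\beta\widetilde\E\Psi-\log\mathcal Z\prec\eta N,\]
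which gives the first claim. Also $\widetilde\E\varpi^{-n}\le e^{O(\eta N)}$, so $\widetilde\E\varpi^{-1}\prec1$ by Jensen's inequality. For operators $\mathsf L$ depending on $X$, the entropy inequality gives
\[\widetilde\E\|\mathsf L\zeta\|^2\prec\sup\|\mathsf L\|_{HS}^2+\mathcal H\sup\|\mathsf L\|^2.\]
Apply this to $\sqrt\eta\,G$ and to $\sqrt\eta\,(\Delta-E)(\Delta+1)^{-1}G$.
\end{proof}

Since the area form is stationary, we may keep $\zeta$ fixed under first variations of the metric. Thus $\partial_h\phi=-GB_h\phi$.

\begin{lemma}\label{tiltSD}
Let $\Theta$ be a smooth function of $(X,x,\phi)$ of the kind used below, with $|\Theta|\le1$. Then
\[|\widetilde\E\,\delta\Theta|\prec\big(\widetilde\E\,|\Theta|\,\|\phi^x\|_*^2\big)^{1/2}+o(1),\]
with a constant independent of $\Theta$.
\end{lemma}
\begin{proof}
Let $V=\int\Theta\mu_x\,dx$. Apply Proposition \ref{div} to $\E_\zeta[e^{\beta\Psi}\Theta]$, and the divergence theorem to $\varpi^n\E_\zeta[e^{\beta\Psi}V]$. Our functions depend on $\zeta$ smoothly through the Gaussian variables $\ip\zeta{Gt_y}$, with derivatives of polynomial growth, so we may differentiate under $\E_\zeta$. We obtain
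\[N\widetilde\E\,\delta\Theta=-\widetilde\E\big[\beta\,\partial_V\Psi+n\varpi^{-1}\partial_V\varpi\big]+o(N).\]
The second term is $O(\sqrt\eta N)$ by Lemma \ref{tilt}.

Let $\Psi'$ be the $L^2$ gradient of $\Psi$ with respect to $\phi_R$. It is a uniformly bounded function, and
\[\partial_V\Psi=-\Re\ip{B_VG\Psi'}\phi+O(\sqrt N\|\phi\|).\]
The error comes from the variation of the test functions, and contributes $O(\eta N)$. Since $\|\beta G\Psi'\|_{H^2}\prec K\sqrt N$, the main term contributes $\prec\sqrt N\,\|\,|V|\phi\|$. Finally, the Cauchy--Schwarz inequality and unfolding give
\[\|\,|V|\phi\|^2\prec\int_{UX}|\Theta|\,\|\phi^x\|_*^2\,dx.\qedhere\]
\end{proof}

\subsection{A vanishing quantity and its derivative}
Fix $\R^J$-valued test functions $t$ and $t'$. Fix a smooth bounded $f:\R\to\R$ with bounded derivatives. For $\eps\in\{1,\frac12,\frac13,\dots\}$ put $G_\eps=G(E+i\eps)$ and
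\[T_y=\ip{\phi_R}{t_y},\qquad S=\int_{UX}f(T_y)\,t_y\,dy,\qquad v_\eps=G_\eps S,\qquad Y_\eps=\eps\Re\ip{v_\eps}{t'_x}.\]
In this section $S$ denotes this uniformly bounded field.

Along a subsequence, $\phi^x$ and all the $v_\eps^x$ converge jointly in law. The limits are $\sG$-invariant fields on $\H$ with finite variance, and we keep the same letters for them. By Lemma \ref{tilt}, $\phi$ is a wave. Moreover $S=\int_\sG f(T_\gamma)t_\gamma\,d\gamma$ and $(\Delta-E-i\eps)v_\eps=S$.

Invariant fields of finite variance correspond to rotation invariant vectors in the $L^2$ space of the limit law. On these vectors $\Delta$ acts as the self-adjoint Casimir operator. Let $S^\sharp$ be the spectral projection of $S$ to the eigenvalue $E$. It is a real wave. The spectral theorem gives, in mean square as $\eps\to0$,
\begin{equation}\label{onshell}
\eps v_\eps\to iS^\sharp,\qquad Y_\eps\to0.
\end{equation}

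Let $\mathcal I$ be the $\sigma$-algebra of invariant events. Put $T=\ip{\phi_R}t$ and $m=\E[f'(T)\mid\mathcal I]$. Let $\tau(\lambda)$ be the $J\times J$ matrix given by \eqref{tau} for the components of $t$, and put $\tau=\tau(E)$.

\begin{lemma}\label{dY}
For fixed $\eps$, the variables $\delta Y_\eps$ are uniformly integrable and converge in law, jointly with the fields. As $\eps\to0$, their limits converge in $L^1$ to
\[\Gamma=\pi\rho\,\sB\big(S^\sharp-m\tau\phi_R,\ \Phi t'\big).\]
\end{lemma}
\begin{proof}
Take all derivatives along $\mu_x$. Then
\begin{align*}
\delta Y_\eps&=\eps\Re\big[\ip{v_\eps}{(\xi t')_x}-\ip{v_\eps}{B_{\mu_x}G_\eps t'_x}+\ip{\delta S}{G_\eps t'_x}\big],\\
\delta S&=\int_{UX}\big[f'(T_y)\,\delta T_y\,t_y+f(T_y)\,\delta t_y\big]\,dy,\\
\delta T_y&=-\Re\ip{B_{\mu_x}Gt_y}\phi+\ip{\phi_R}{\delta t_y}.
\end{align*}
The function $y\mapsto\delta T_y$ has $L^2$ norm $\prec\eta^{-1}\|\phi^x\|_*$. So for fixed $\eta$ and $\eps$, the points $x$ of small injectivity radius contribute $o(1)$ in $L^1$. At the other points, Lemma \ref{locality} shows that $y\mapsto\ip{t_y}{G_\eps t'_x}$ has arbitrarily small $L^2$ norm outside a large ball. Inside that ball, the same lemma lets us replace the resolvents by those of $\H$.

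The resulting expressions converge uniformly in $\eta$ as the ball grows. Indeed, write $G_{0,\eps}=G_0(E+i\eps)$. For $y\in\H$ and all small $\eta\ge0$,
\begin{equation}\label{decay}
\big|(B_\mu G_0(E+i\eta)t_\gamma)(y)\big|\prec e^{-\frac32d(y)-\frac12d(\gamma)},\qquad|\ip{t_\gamma}{G_{0,\eps}t'}|\prec e^{-(\frac12+c\eps)d(\gamma)}.
\end{equation}
Also $\delta t_\gamma=O(e^{-2d(\gamma)})$. So $\delta Y_\eps$ is approximated in $L^1$ by continuous local functions of the fields that are bounded in $L^2$. This proves the first claim. The limit is
\begin{multline*}
\eps\Re\big[\ip{v_\eps}{\xi_0t'}-\sB(v_\eps,G_{0,\eps}t')\big]\\
-\Re\int_\H\phi(y)\cdot\int_\sG f'(T_\gamma)\,k_{\eps,y}(\gamma)\,d\gamma\,dy+O_{L^1}(\eps),
\end{multline*}
where the error collects the terms containing $\delta t_\gamma$, and
\[k_{\eps,y}(\gamma)=\eps\,(B_\mu G_0^+t_\gamma)(y)\,\ip{t_\gamma}{\Re G_{0,\eps}t'}.\]
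By \eqref{onshell}, the first line tends to $-\Re\sB(iS^\sharp,G_0^+t')=\pi\rho\,\sB(S^\sharp,\Phi t')$.

By \eqref{decay}, $k_{\eps,y}$ has $L^1(\sG)$ norm $\prec e^{-3d(y)/2}$, and it tends to $0$ uniformly in $\gamma$. The Howe--Moore theorem \cite{HM79} says that the correlations of $f'(T_\gamma)-m$ vanish at infinity. Hence
\[\int_\sG(f'(T_\gamma)-m)\,k_{\eps,y}(\gamma)\,d\gamma\to0\quad\text{in }L^2.\]
By dominated convergence in $y$, we may replace $f'(T_\gamma)$ by $m$.

By \eqref{tau}, $\int k_{\eps,y}\,d\gamma$ is the value at $y$ of $B_\mu$ applied to
\[\eps\,G_0^+\tau(\Delta)\Re G_{0,\eps}\,t'=\frac\eps{(\Delta-E)^2+\eps^2}\,\tau(\Delta)\,t'.\]
This function tends to $\pi\rho\,\tau\Phi t'$. So the second line tends to $-\pi\rho\,m\,\sB(\tau\phi_R,\Phi t')$.
\end{proof}

\subsection{Endgame for the proof of Proposition \ref{linear}}
Fix $\eps'>0$ and take any $M$ large enough for \eqref{compact}. Let $p$, with $|p|\le1$, be a smooth compactly supported function of $\ip\phi{t^1_x},\dots,\ip\phi{t^M_x}$. Write
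\[\phi=(E+1)(\Delta+1)^{-1}\phi+(\Delta-E)(\Delta+1)^{-1}\phi.\]
Apply \eqref{compact} to the first term and Lemma \ref{tilt} to both. On $\supp p$ we get $\|\phi^x\|_*^2\le C_p+Y$, where $\widetilde\E Y\prec\eps'+o(1)$.

Apply Lemma \ref{tiltSD} to $\Theta=p\sin Y_\eps$. We have
\[\delta\Theta=p\cos(Y_\eps)\,\delta Y_\eps+\sin(Y_\eps)\,\delta p.\]
As in the proof of Lemma \ref{dY}, the variables $\delta p$ are uniformly integrable. Let $g\to\infty$ and then $\eps\to0$. By \eqref{onshell} and Lemma \ref{dY},
\[|\E[p\,\Gamma]|\prec\sqrt{\eps'}.\]
The variable $\Gamma$ is an integrable function of $\phi$, and $M$, $p$ and $\eps'$ are arbitrary. Hence $\Gamma=0$. This holds for every $t'$, so Lemma \ref{algebra}(1) gives
\[S^\sharp=m\tau\phi_R.\]

Evaluate at $o$, take the scalar product with $\phi_R(o)$, and condition on $\mathcal I$. Since $\phi_R$ is a wave, we may replace $S^\sharp$ by $S$. By invariance,
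\[\E[S(o)\cdot\phi_R(o)\mid\mathcal I]=\E\Big[f(T)\int_\sG t(\gamma^{-1}o)\cdot\phi_R(\gamma^{-1}o)\,d\gamma\Bigm|\mathcal I\Big]=\E[Tf(T)\mid\mathcal I].\]
Put $\Sigma=\E[\phi_R(o)\phi_R(o)^T\mid\mathcal I]$. We have shown that
\[\E[Tf(T)\mid\mathcal I]=\tr(\tau\Sigma)\,\E[f'(T)\mid\mathcal I]\]
for all $f$. This is Stein's characterization of the centered Gaussian law with variance $\tr(\tau\Sigma)$.

Since $t$ is arbitrary, the law of $\phi_R$ given $\mathcal I$ is $\nu_\Sigma$. Therefore $\E F(\phi_R)\le F^*$. This contradicts Lemma \ref{tilt}, and proves Proposition \ref{linear} and Theorem \ref{key}.\qed

\begin{thebibliography}{HHW26}
\bibitem[ABL]{ABL} M. Abert, N. Bergeron and E. Le Masson, \emph{Eigenfunctions and random waves in the Benjamini--Schramm limit}, arXiv:1810.05601.
\bibitem[AM25]{AM25} N. Anantharaman and L. Monk, \emph{Friedman--Ramanujan functions in random hyperbolic geometry and application to spectral gaps II}, preprint (2025).
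\bibitem[AW15]{AW15} M. Aizenman and S. Warzel, \emph{On the ubiquity of the Cauchy distribution in spectral problems}, Probab. Theory Related Fields \textbf{163} (2015).
\bibitem[BFB97]{BFB97} P. Brouwer, K. Frahm and C. Beenakker, \emph{Quantum mechanical time-delay matrix in chaotic scattering}, Phys. Rev. Lett. \textbf{78} (1997).
\bibitem[BGS84]{BGS84} O. Bohigas, M.-J. Giannoni and C. Schmit, \emph{Characterization of chaotic quantum spectra and universality of level fluctuation laws}, Phys. Rev. Lett. \textbf{52} (1984).
\bibitem[BH26]{BH26} P. Bourgade and J. Huang, \emph{Loop equations characterize random matrix statistics}, arXiv:2607.07617.
\bibitem[BS19]{BS19} \'A. Backhausz and B. Szegedy, \emph{On the almost eigenvectors of random regular graphs}, Ann. Probab. \textbf{47} (2019).
\bibitem[Gar07]{Gar07} J. Garnett, \emph{Bounded analytic functions}, Springer, 2007.
\bibitem[GPV88]{GPV88} M. Guo, G. Papanicolaou and S. Varadhan, \emph{Nonlinear diffusion limit for a system with nearest neighbor interactions}, Comm. Math. Phys. \textbf{118} (1988).
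\bibitem[Hel84]{Hel84} S. Helgason, \emph{Groups and geometric analysis}, Academic Press, 1984.
\bibitem[HHW26]{HHW26} Y. He, J. Huang and X. Wang, \emph{Bulk universality of random regular graphs}, arXiv:2610.08127.
\bibitem[HM79]{HM79} R. Howe and C. Moore, \emph{Asymptotic properties of unitary representations}, J. Funct. Anal. \textbf{32} (1979).
\bibitem[HMT25]{HMT25} W. Hide, D. Macera and J. Thomas, \emph{Spectral gap with polynomial rate for Weil--Petersson random surfaces}, preprint (2025).
\bibitem[Kat66]{Kat66} T. Kato, \emph{Wave operators and similarity for some non-selfadjoint operators}, Math. Ann. \textbf{162} (1966).
\bibitem[KT26]{KT26} E. Kim and Z. Tao, \emph{Polynomial bounds for eigenfunctions and eigenvalues on random covers of hyperbolic surfaces}, arXiv:2603.01127.
\bibitem[LW24]{LW24} M. Lipnowski and A. Wright, \emph{Towards optimal spectral gaps in large genus}, Ann. Probab. \textbf{52} (2024).
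\bibitem[Meh04]{Meh04} M. L. Mehta, \emph{Random matrices}, third ed., Elsevier, 2004.
\bibitem[Mir13]{Mir13} M. Mirzakhani, \emph{Growth of Weil--Petersson volumes and random hyperbolic surfaces of large genus}, J. Differential Geom. \textbf{94} (2013).
\bibitem[MM24]{MM24} J. Marklof and L. Monk, \emph{The moduli space of twisted Laplacians and random matrix theory}, arXiv:2407.10778.
\bibitem[Mon22]{Mon22} L. Monk, \emph{Benjamini--Schramm convergence and spectra of random hyperbolic surfaces of high genus}, Anal. PDE \textbf{15} (2022).
\bibitem[Nau22]{Nau22} F. Naud, \emph{Random covers of compact surfaces and smooth linear spectral statistics}, arXiv:2209.07941.
\bibitem[OAI26]{OAI26} OpenAI, \emph{GOE bulk universality for fixed-degree random regular graphs}, preprint (2026), \url{https://github.com/openai/math}.
\bibitem[Rud23]{Rud23} Z. Rudnick, \emph{GOE statistics on the moduli space of surfaces of large genus}, Geom. Funct. Anal. \textbf{33} (2023).
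\bibitem[RW23]{RW23} Z. Rudnick and I. Wigman, \emph{On the central limit theorem for linear eigenvalue statistics on random surfaces of large genus}, J. Anal. Math. \textbf{151} (2023).
\bibitem[RW25]{RW25} Z. Rudnick and I. Wigman, \emph{Almost sure GOE fluctuations of energy levels for hyperbolic surfaces of high genus}, Ann. Henri Poincar\'e \textbf{26} (2025).
\bibitem[Tro92]{Tro92} A. Tromba, \emph{Teichm\"uller theory in Riemannian geometry}, Birkh\"auser, 1992.
\bibitem[WX22]{WX22} Y. Wu and Y. Xue, \emph{Random hyperbolic surfaces of large genus have first eigenvalues greater than $\frac3{16}-\epsilon$}, Geom. Funct. Anal. \textbf{32} (2022).
\end{thebibliography}

\end{document}
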